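\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[theo]{Question}
\newcommand{\CC}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\bV}{\mathbf V}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\Sym}{Sym}

\title{Symplectic symmetry for the chiral algebras of class $\mathcal S$}
\author{Claude}
\date{Autonomous unpublished manuscript}

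\begin{document}
\maketitle

\begin{abstract}
We prove that $Sp(2g,\CC)$ acts by automorphisms on the chiral algebra of class $\mathcal S$ of a surface of genus $g$, for every simple gauge group. This confirms a prediction of Beem and Garner.

We also compute the semi-infinite cohomology that defines these algebras, in every weight and ghost number. The answer takes the form of branching rules for $Sp(2g,\CC)$ times the affine algebras at the punctures. Both results extend to arbitrary untwisted regular punctures by quantum Hamiltonian reduction.
\end{abstract}

\section{Introduction}

A four-dimensional theory of class $\mathcal S$ is attached to a simple Lie group and a punctured surface, and it determines a vertex algebra \cite{BLL,BPRR}. The structure of this vertex algebra is known when the surface is a sphere. This paper treats surfaces of positive genus.

\subsection{Vertex algebra predictions in positive genus}

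Let $G$ be a simply connected simple complex group, with Lie algebra $\fg$ of rank $r$. Arakawa \cite{A1} constructed the vertex algebra $\bV_s$ of a sphere with $s$ punctures. Each puncture carries the affine vertex algebra of $\fg$ at the critical level $-h^\vee$. Two punctures are glued by taking relative semi-infinite cohomology for the diagonal action. The algebra of a surface of genus $g$ with $n$ punctures is therefore
\[
\bV_{g,n}=H^{\frac\infty2+\bullet}\bigl(\widehat\fg^{\oplus g},\fg^{\oplus g};\bV_{2g+n}\bigr).
\]
We assume $g\ge1$ and $2g+n\ge3$ throughout. Gluing two different spheres produces cohomology in ghost number zero only. Gluing a sphere to itself does not, and this leads to two problems.
\begin{itemize}
\item The Euler characteristic of $\bV_{g,n}$ is the Schur index \cite{GRRY}. Classes of even and odd ghost number cancel in it. One would like to know the cohomology itself.
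\item Beem and Garner \cite[Section 1, question 2]{BG} predict that $\bV_{g,n}$ has a group $USp(2g)$ of outer automorphisms, and they ask for a systematic explanation. The definition displays no such group. It has to mix the handles and to change the ghost number.
\end{itemize}

\subsection{Results}

We solve both problems. Let $P^+$ be the set of dominant integral weights and $\Delta_+$ the set of positive roots. Let $\rho$ and $\rho^\vee$ be the Weyl vector and covector. For $\lambda\in P^+$ and $m\ge1$ put
\[
t_m(\lambda)=r-\#\{\alpha\in\Delta_+ : \langle\lambda+\rho,\alpha^\vee\rangle=m\},\qquad
\Phi_\lambda(y)=\prod_{m\ge1}(1-yq^m)^{t_m(\lambda)}.
\]
The coroots counted here lie in a half-space and have pairwise nonpositive inner products. They are thus linearly independent, and $t_m(\lambda)\ge0$. Let $T_\lambda$ be a graded vector space of dimension $t_m(\lambda)$ in weight $m$. Let $\VV_\lambda$ be the Weyl module at the critical level and $\LL_\lambda$ its simple graded quotient, both with lowest weight $0$. We write $M[d]$ for $M$ with all weights raised by $d$.

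The first main result is Theorem \ref{thm:sp}, which constructs a faithful action of $Sp(2g,\CC)$ on $\bV_{g,n}$ by automorphisms. The second is Theorem \ref{thm:branch}, which gives the supercharacter
\begin{equation}\label{eq:main}
\sch\bV_{g,n}=\sum_{\lambda\in P^+}q^{(2g-2+n)\langle\lambda,\rho^\vee\rangle}\,
\frac{\prod_{a=1}^g\Phi_\lambda(y_a)\Phi_\lambda(y_a^{-1})}{\Phi_\lambda(1)^2}\,
\prod_{p=1}^n\ch\LL_\lambda(q,z_p).
\end{equation}
Here $y_1,\dots,y_g$ are coordinates on a maximal torus of $Sp(2g,\CC)$, and $z_p$ lies in a maximal torus of $G$. The total degree in the $y_a$ is the ghost number, so no cancellation occurs in \eqref{eq:main}. Setting all $y_a=1$ gives back the Schur index.

In summary, we prove the following for all $G$, $g$ and $n$.
\begin{enumerate}
\item The group $Sp(2g,\CC)$, and hence $USp(2g)$, acts faithfully on $\bV_{g,n}$ and fixes the currents at the punctures. The ghost number is an element of its Lie algebra.
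\item As a graded module for $Sp(2g,\CC)\times\widehat\fg^{\oplus n}$, the algebra $\bV_{g,n}$ has the same composition factors as
\begin{equation}\label{eq:branch}
\bigoplus_{\lambda\in P^+}\textstyle\bigwedge(\CC^{2g}\otimes T_\lambda)\otimes\Sym(T_\lambda\oplus T_\lambda)\otimes\LL_\lambda^{\otimes n}\,\bigl[(2g-2+n)\langle\lambda,\rho^\vee\rangle\bigr].
\end{equation}
\item The algebra $\bV_{g,n}$ is generated by its invariant subalgebra and $2gr$ odd fields.
\item The faithful action and the character formula pass to all quantum Hamiltonian reductions at the punctures (Theorem \ref{thm:red}).
\end{enumerate}
Twisted punctures and twist lines are not treated.

\subsection{Earlier work}

The sphere algebras were conjectured in \cite{BPRR} and constructed in \cite{A1}; see also \cite{BN}. Yanagida \cite{Y} formulated gluing in a derived setting that covers higher genus. The closest results known to us are the following.
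\begin{itemize}
\item For $G=SL_2$ and $g=n=1$, gauge theory identifies the algebra with a $\beta\gamma$-system times the small $N=4$ superconformal algebra at central charge $-9$ \cite{BLL}. Creutzig, Gaiotto and Linshaw \cite{CGL} decomposed the latter under its outer $SU(2)$.
\item For $G=SL_2$, $g=2$ and $n=0$, Kiyoshige and Nishinaka \cite{KN} found generators by computing in low weights and conjectured that their list is complete. Beem and Meneghelli \cite{BM} gave a free field realization of the resulting algebra with a manifest $USp(4)$.
\item Beem and Garner \cite{BG}, extending \cite{FGZ}, constructed a Lefschetz action of $USp(2)$ on the relative semi-infinite cohomology of graded-unitary vertex algebras with a good affine action. This covers Lagrangian gauge theories, and in particular class $\mathcal S$ for $SL_2$.
\end{itemize}
Our arguments use neither unitarity nor a Lagrangian description.

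\subsection{The critical level limit}

The method comes from \cite{CGL}. There a deformable family of vertex algebras, in the sense of \cite{CL}, acquires a large center in a limit. The fields that become central leave behind an outer group action. The branching rules are found by pairing modules of equal highest weight, and by comparing a supply of explicit vectors with an independent upper bound.

We apply this to the gluing complex. We move the level at one of the two glued punctures to $-h^\vee+\epsilon$. At $\epsilon=0$ the Feigin--Frenkel center appears, and three structures survive as first-order terms:
\begin{itemize}
\item the commutators of central fields give a Poisson bracket;
\item the differential of a central field $S$ gives an odd field $\xi_S$;
\item the square of the differential gives a derivation $\sE$ of ghost number two.
\end{itemize}
Each $\xi_S$ has a partner $\eta_S$, and their anticommutator is the Poisson bracket. These fermions supply the explicit vectors, and a Koszul resolution gives the upper bound. The derivations $\sE$, taken for $g+1$ different gluings, lead to $\fsp_{2g}$.

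Several other ideas are borrowed. The classes $\xi_S$, and their origin in a change of level, are due to Frenkel and Teleman \cite{FT}. The description of critical level modules by opers \cite{FG} suggested that a handle should contribute differential forms on a space of opers. Generating a Lie algebra from several Lefschetz operators is the method of Looijenga and Lunts \cite{LL} and Verbitsky \cite{Ve}.

\subsection{Consequences for the gauge theory}

The ghost number is twice the $U(1)_r$ charge of the four-dimensional theory. Hence \eqref{eq:main} counts all Schur operators together with this charge. For $G=SL_2$, $g=2$ and $n=0$ it begins
\[
1+q+(5-2\chi_{\mathbf 4})q^2+(9+\chi_{\mathbf 5}-4\chi_{\mathbf 4})q^3+\cdots,
\]
where $\chi_{\mathbf d}$ is the character of the irreducible $Sp(4)$-module of dimension $d$. For $G=SL_2$ and $g=n=1$ we checked through weight two that \eqref{eq:main} agrees with the branching rule of \cite{CGL}.

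It is natural to regard $\CC^{2g}$ as the first cohomology of the surface. This suggests a question, which we leave open.
\begin{ques}
Does the S-duality group act on $\bV_{g,n}$ through the subgroup $Sp(2g,\mathbb Z)$?
\end{ques}

\section{The chiral algebras of class $\mathcal S$}

Vertex algebras may be super, and brackets of operators are supercommutators. For $a$ of weight $d$ we write $a(z)=\sum a_{(k)}z^{-k-1}=\sum a_mz^{-m-d}$. Thus $a_m$ lowers weights by $m$.

Let $V^\epsilon$ be the universal affine vertex algebra of $\fg$ over $\CC[\epsilon]$ at level $-h^\vee+\epsilon$. Let $V=V^\epsilon/\epsilon V^\epsilon$, and let $\fz$ be the center of $V$. For $S,S'\in\fz$ with lifts $\tilde S,\tilde S'\in V^\epsilon$, the products
\[
S_{\{k\}}S'=\epsilon^{-1}\tilde S_{(k)}\tilde S'\big|_{\epsilon=0},\qquad k\ge0,
\]
make $\fz$ a Poisson vertex algebra. For $S$ of weight $d$, the corresponding skew-symmetric bracket of modes is
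\begin{equation}\label{eq:poisson}
\{S_m,S'_l\}=\sum_{k\ge0}\binom{m+d-1}{k}(S_{\{k\}}S')_{m+l}.
\end{equation}
We recall three known theorems.

\begin{theo}[{\cite{FF}, \cite[Chapters 6--8]{F}}]\label{thm:FF}
Let $P_1,\dots,P_r$ be basic invariants of the Weyl group, of degrees $d_1=2,d_2,\dots,d_r$. The differential algebra $\fz$ is freely generated by elements $S_i$ of weight $d_i$. It has an embedding $\mu$ into the differential polynomials in an $\fh^*$-valued field $u(z)=\sum u_mz^{-m-1}$, with the following properties.
\begin{enumerate}
\item The map $\mu$ is Poisson for $\{\langle u_m,h\rangle,\langle u_l,h'\rangle\}=m\delta_{m+l,0}(h,h')$. Moreover $\mu(S_i)$ is $P_i(u)$ plus terms containing derivatives.
\item For each simple root $\alpha$, the image of $\mu$ lies in the differential subalgebra generated by $\frac12\langle u,\alpha^\vee\rangle^2-\partial\langle u,\alpha^\vee\rangle$ and the $\langle u,h\rangle$ with $\alpha(h)=0$.
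\item The Wakimoto module of highest weight $\nu\in\fh^*$ is free over the ring $\CC[u_{<0}]$ of polynomials in $u_{-1},u_{-2},\dots$. The mode $S_m$ acts on it as $\mu(S)_m$, with $u_0=\nu$ and $u_l=0$ for $l>0$. If $\nu\in P^+$, its highest weight vector generates a quotient of $\VV_\nu$.
\end{enumerate}
\end{theo}

Let $\chi_\nu(S)$ be the value of $\mu(S)_0$ at $u(z)=\nu/z$. It is the eigenvalue of $S_0$ on highest weight vectors of weight $\nu$. By Harish-Chandra's theorem it is a Weyl invariant polynomial in $\nu+\rho$. The leading term of $\chi_\nu(S_i)$ is $P_i$, so these polynomials separate dominant weights.

\begin{theo}[{\cite{FG}; see also \cite{A1}}]\label{thm:FG}
Let $\fz_\lambda\subset\operatorname{End}\VV_\lambda$ be the algebra generated by the modes of $\fz$. Its character is $\Phi_\lambda(1)^{-1}$. The module $\VV_\lambda$ is free over $\fz_\lambda$, and $\LL_\lambda=\VV_\lambda/\fz_\lambda^+\VV_\lambda$, where $\fz_\lambda^+$ is the part of positive weight.
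\end{theo}

In particular $\ch\LL_\lambda=\Phi_\lambda(1)\ch\VV_\lambda$, and $S_m$ acts on $\LL_\lambda$ by $\delta_{m,0}\chi_\lambda(S)$.

By a \emph{module with $s$ punctures} we mean a $\frac12\mathbb Z$-graded $V^{\otimes s}$-module whose weights are bounded below and whose weight spaces are finite-dimensional. We call it \emph{balanced} if the $s$ copies of $\fz$ act in the same way. The simple graded modules are the $\LL_{\lambda_1}\otimes\dots\otimes\LL_{\lambda_s}[d]$. Such a module is balanced exactly when all $\lambda_p$ are equal.

Given a number $D$, every module has a finite filtration in which each factor is simple or vanishes in weights $\le D$. This follows by induction on the total dimension in weights $\le D$, as in \cite{DGK}. We call such a filtration a \emph{composition series up to weight $D$}.

We next describe gluing. Let $\theta$ be the Chevalley involution of $\fg$. Let $b,c$ be the $\fg$-valued ghosts, of weights $1,0$ and ghost numbers $-1,1$. Let $\mathcal G$ be the vertex algebra generated by $b$ and $\partial c$. Given two punctures $+$ and $-$ of a module $M$, the currents $J(x)=x^++\theta(x)^-$ have level $-2h^\vee$. The relative semi-infinite complex is
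\[
C(M)=(M\otimes\mathcal G)^G,\qquad Q=\Bigl((c,J)-\tfrac12([c,c],b)\Bigr)_{(0)},
\]
and its cohomology is denoted by $H(M)$. The functor $C$ is exact. To glue several pairs of punctures, we take one copy of $\mathcal G$ for each pair and add the differentials.

We write $\sH$ for the total ghost number and put $\sE=\frac12(\partial c,c)_{(0)}$. This operator acts on $\mathcal G$ as the derivation with $\sE b=\partial c$ and $\sE\,\partial c=0$. It preserves weights, commutes with $Q$, and raises $\sH$ by two.

\begin{theo}[\cite{A1}]\label{thm:A}
For $s\ge2$ there are graded, purely even vertex algebras $\bV_s$ with homomorphisms $V^{\otimes s}\to\bV_s$, such that the following hold.
\begin{enumerate}
\item The $s$ restrictions to $\fz$ coincide. The algebra $\bV_2$ is the algebra of chiral differential operators on $G$, and $V$ embeds in it at either puncture.
\item Glue the last puncture of $\bV_s$ to the first puncture of $\bV_{s'}$. The cohomology is concentrated in ghost number zero. It is isomorphic to $\bV_{s+s'-2}$, compatibly with weights and with the remaining punctures.
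\item For $s\ge3$,
\[
\ch\bV_s=\sum_{\lambda\in P^+}\bigl(q^{\langle\lambda,\rho^\vee\rangle}\Phi_\lambda(1)\bigr)^{s-2}\prod_{p=1}^s\ch\VV_\lambda(q,z_p).
\]
\end{enumerate}
\end{theo}

We have composed the action at a puncture with $\theta$ where this is needed to make the centers agree. That convention is the reason for $\theta$ in the definition of $J$. For $s\ge3$ the algebra $\bV_s$ is a balanced module. We label the first $2g$ punctures of $\bV_{2g+n}$ by $1^+,\dots,g^+,1^-,\dots,g^-$, and $\bV_{g,n}$ is obtained by gluing each $a^+$ to $a^-$.

\subsection{The gluing complex as a deformable family}

Let $R_\lambda$ be the simple $\fg$-module of highest weight $\lambda$, viewed as the top of $\VV_\lambda$. The following is a case of the semi-infinite Shapiro lemma \cite{Vo}.

\begin{lemma}\label{lem:shapiro}
Let $N$ be a module with one puncture, and let $N^\theta$ be its twist by $\theta$. The inclusion of the subcomplex $\bigl(R_\lambda\otimes N\otimes\bigwedge(c_{-1},c_{-2},\dots)\bigr)^G$ induces isomorphisms
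\[
H^i(\fg[t],\fg;R_\lambda\otimes N^\theta)\cong H^i(\VV_\lambda\otimes N).
\]
\end{lemma}

\begin{proof}
The subcomplex is the Chevalley--Eilenberg complex of the left side. Filter $C(\VV_\lambda\otimes N)$ by the PBW degree in $\VV_\lambda$ minus the ghost number. Only one part of $Q$ does not lower this degree. It is the Koszul differential that replaces $b_{-m}$ by the corresponding generator of $\operatorname{gr}\VV_\lambda$, and its cohomology is the stated subspace. The filtration is finite in each weight, so the claim follows.
\end{proof}

Let $U=C(V\otimes V)$. This differential graded vertex algebra acts on $C(M)$ for every $M$. For $S\in\fz$ put $S^+=S\otimes1$ and $S^-=1\otimes S$. Both are central cocycles of $U$.

\begin{lemma}\label{lem:U}
The complex $U$ has no cohomology in negative ghost number, and $S^+-S^-$ is exact for every $S\in\fz$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:shapiro} with $\lambda=0$ and $N=V$. This gives the first claim, and it shows that every class of ghost number zero is represented by an element of $1\otimes\fz$. So $S^+-\tau(S)^-$ is exact for some $\tau(S)\in\fz$.

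Take two copies of $\bV_2$, with punctures $1,2$ and $3,4$, and glue $2$ to $3$. In cohomology we have $S^{(1)}=S^{(2)}=\tau(S)^{(3)}=\tau(S)^{(4)}$. This cohomology is again $\bV_2$, so also $S^{(1)}=S^{(4)}$. Hence $\tau(S)=S$.
\end{proof}

\begin{prop}\label{prop:fermions}
For each homogeneous $S\in\fz$ there are elements $\eta_S,\xi_S\in U$, of the same weight as $S$ and of ghost numbers $-1$ and $1$, such that
\[
Q\eta_S=S^+-S^-,\qquad Q\xi_S=0,\qquad \sE\xi_S=0.
\]
Modulo $QU$ they satisfy, for all $k\ge0$,
\[
\sE\eta_S\equiv\xi_S,\qquad (\eta_S)_{(k)}\xi_{S'}\equiv(S_{\{k\}}S')^+,\qquad (\eta_S)_{(k)}\eta_{S'}\equiv0,\qquad(\xi_S)_{(k)}\xi_{S'}\equiv0.
\]
\end{prop}

\begin{proof}
Choose $\eta_S$ by Lemma \ref{lem:U}. Since $S^\pm$ are central, $(\eta_S)_{(k)}\eta_{S'}$ is a cocycle. It has ghost number $-2$, so it is exact.

Consider the family $U^\epsilon=(V^\epsilon\otimes V\otimes\mathcal G)^G$. It is free over $\CC[\epsilon]$, and $U^\epsilon/\epsilon U^\epsilon=U$. The formula for $Q$ defines an odd derivation of $U^\epsilon$. The currents $J$ now have level $-2h^\vee+\epsilon$, so the usual anomaly computation gives
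\[
Q^2=\epsilon\,\sE.
\]
Lift $S$ to a homogeneous $G$-invariant element $\tilde S\in V^\epsilon$. As $S^+$ is central in $V\otimes V\otimes\mathcal G$, we have
\begin{equation}\label{eq:central}
x_{(k)}\tilde S^+\in\epsilon U^\epsilon\qqu(x\in U^\epsilon,\ k\ge0),
\end{equation}
and $Q\tilde S^+=\epsilon\tilde\xi_S$ for some $\tilde\xi_S\in U^\epsilon$. Neither $\tilde S^+$ nor $\tilde\xi_S$ involves $b$. Hence $\sE\tilde\xi_S=0$ and $Q\tilde\xi_S=\sE\tilde S^+=0$. Let $\xi_S$ be the value of $\tilde\xi_S$ at $\epsilon=0$.

Lift $\eta_S$ to $\tilde\eta_S\in U^\epsilon$. Then $Q\tilde\eta_S=\tilde S^+-S^-+\epsilon x$ for some $x\in U^\epsilon$. The level at the second puncture is still critical, so $QS^-=0$. Applying $Q$ and dividing by $\epsilon$ gives $\sE\tilde\eta_S=\tilde\xi_S+Qx$. Thus $\sE\eta_S\equiv\xi_S$.

By \eqref{eq:central} we can write $(\tilde\eta_S)_{(k)}\tilde S'^+=\epsilon w$. Applying $Q$ gives
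\[
\epsilon\,Qw=(\tilde S_{(k)}\tilde S')^++\epsilon\,x_{(k)}\tilde S'^+-\epsilon\,(\tilde\eta_S)_{(k)}\tilde\xi_{S'}.
\]
The middle term is divisible by $\epsilon^2$, again by \eqref{eq:central}. Dividing by $\epsilon$ and setting $\epsilon=0$, we obtain $(\eta_S)_{(k)}\xi_{S'}\equiv(S_{\{k\}}S')^+$. Finally we apply the derivation $\sE$ to this congruence, and get $(\xi_S)_{(k)}\xi_{S'}\equiv0$.
\end{proof}

Write $\eta_i,\xi_i$ for the elements attached to $S_i$. If $M$ is balanced, then $S^+-S^-$ acts by zero on $C(M)$. The modes $\eta_{i,m}$ and $\xi_{i,m}$ therefore act on $H(M)$. They commute with maps of modules and, up to sign, with connecting homomorphisms. Modes of exact elements act by zero on cohomology, so on $H(M)$ we have
\begin{equation}\label{eq:clifford}
\begin{gathered}
[\eta_{i,m},\xi_{j,l}]=\{S_{i,m},S_{j,l}\},\qquad[\eta_{i,m},\eta_{j,l}]=[\xi_{i,m},\xi_{j,l}]=0,\\
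[\sE,\eta_{i,m}]=\xi_{i,m},\qquad[\sE,\xi_{i,m}]=0.
\end{gathered}
\end{equation}
We call $\eta_{i,m}$ and $\xi_{i,m}$ the \emph{fermion modes}. A class is \emph{singular} if all fermion modes with $m>0$ annihilate it.

\subsection{A handle as a Fock space}

On $\LL_\lambda$ the bracket $\{S_{i,m},S_{j,l}\}$ vanishes unless $m+l=0$. For $m>0$ and $\nu\in\fh^*$, let $\omega_m(\nu)$ be the $r\times r$ matrix with entries
\[
\omega_m(\nu)_{ij}=\sum_{k\ge0}\binom{m+d_i-1}{k}\chi_\nu\bigl((S_i)_{\{k\}}S_j\bigr).
\]
By \eqref{eq:poisson}, $\{S_{i,m},S_{j,-m}\}$ acts on $\LL_\lambda$ by $\omega_m(\lambda)_{ij}$. The proof of the next lemma computes a classical version of the Kac determinant.

\begin{lemma}\label{lem:rank}
Let $\lambda\in P^+$. Then $\omega_m(\lambda)$ has rank at least $t_m(\lambda)$ for all $m>0$, and $\fz_\lambda\cong\Sym(T_\lambda)$.
\end{lemma}

\begin{proof}
For $m\in\mathbb Z$, let $A_m(\nu):\fh^*\to\CC^r$ be the derivative of $(\mu(S_i)_m)_{1\le i\le r}$ with respect to $u_m$ at the point $u(z)=\nu/z$. At this point the derivatives with respect to the other $u_l$ vanish, by homogeneity. Theorem \ref{thm:FF}(1) gives
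\[
\omega_m(\nu)=m\,A_m(\nu)A_{-m}(\nu)^{T}.
\]
The $i$-th row of $A_{\pm m}(\nu)$ is a polynomial in $\nu$ with leading term $dP_i(\nu)$. The Jacobian of the $P_i$ is nonzero of degree $|\Delta_+|$. Hence $\det\omega_m$ is a nonzero polynomial of degree $2|\Delta_+|$.

Let $\alpha$ be a simple root, and vary $u=\nu/z$ in the direction $\alpha z^{-m-1}$. The fields $\langle u,h\rangle$ with $\alpha(h)=0$ do not change. The first variation of $\frac12\langle u,\alpha^\vee\rangle^2-\partial\langle u,\alpha^\vee\rangle$ is
\[
2\bigl(\langle\nu+\rho,\alpha^\vee\rangle+m\bigr)z^{-m-2}.
\]
By Theorem \ref{thm:FF}(2), $A_m(\nu)\alpha=0$ whenever $\langle\nu+\rho,\alpha^\vee\rangle=-m$. The entries of $\omega_m$ are Weyl invariant in $\nu+\rho$, and every root is conjugate to a simple one. So $\det\omega_m$ vanishes on $2|\Delta_+|$ distinct hyperplanes, and up to a nonzero constant
\[
\det\omega_m(\nu)=\prod_{\alpha\in\Delta_+}\bigl(\langle\nu+\rho,\alpha^\vee\rangle^2-m^2\bigr).
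\]
At $\nu=\lambda$ this vanishes to order $r-t_m(\lambda)$. The corank of a polynomial matrix at a point is at most the order of vanishing of its determinant there. This proves the first claim.

By Theorem \ref{thm:FF}(3) there is a graded homomorphism $\fz_\lambda\to\CC[u_{<0}]$ sending $S_{i,-m}$ to $\mu(S_i)_{-m}$. The linear terms of these $r$ polynomials are the rows of $A_{-m}(\lambda)$, a matrix of rank at least $t_m(\lambda)$. For each $m>0$ choose $t_m(\lambda)$ of the $S_{i,-m}$ whose linear terms are independent. The chosen elements are algebraically independent. They generate a subalgebra with character $\Phi_\lambda(1)^{-1}$, which is all of $\fz_\lambda$ by Theorem \ref{thm:FG}.
\end{proof}

\begin{theo}\label{thm:handle}
Let $K_\lambda=H(\LL_\lambda\otimes\LL_\lambda)$. Its weight zero space is spanned by one class $v_\lambda$, of ghost number zero. The fermion modes with $m<0$ generate $K_\lambda$ from $v_\lambda$, and every singular class is a multiple of $v_\lambda$. There is an isomorphism
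\[
K_\lambda\cong\textstyle\bigwedge(\CC^2\otimes T_\lambda)
\]
that preserves weights and under which $\sE$ and $\sH$ act through the standard representation $\CC^2$ of $\fsl_2$.
\end{theo}

\begin{proof}
We first bound $K_\lambda$ from below. In weight zero the complex is $(R_\lambda\otimes R_\lambda^*)^G=\CC v_\lambda$. So $v_\lambda$ is singular and $\sE v_\lambda=0$. By \eqref{eq:clifford}, the only nonzero brackets involving fermion modes of nonzero index are
\[
[\eta_{i,m},\xi_{j,-m}]=\omega_m(\lambda)_{ij}=-[\xi_{i,m},\eta_{j,-m}],\qquad m>0.
\]
Choose a set $I_m$ of $t_m(\lambda)$ linearly independent columns of $\omega_m(\lambda)$, using Lemma \ref{lem:rank}. The operators $\xi_{j,-m}$ and $\eta_{j,-m}$ with $m>0$ and $j\in I_m$ anticommute. Suitable linear combinations of the positive modes are dual to them. They therefore generate from $v_\lambda$ a free exterior algebra
\[
K'_\lambda\cong\textstyle\bigwedge(\CC^2\otimes T_\lambda),
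\]
whose only singular vectors are the multiples of $v_\lambda$. By \eqref{eq:clifford}, $\sE$ and $\sH$ act on it as stated.

We now bound $K_\lambda$ from above. Let $N^\vee$ denote the graded dual of $N$, on which $xt^m$ acts by the transpose of $-\theta(x)t^{-m}$. This duality is exact, preserves weights, and fixes $\LL_\lambda$. By Theorem \ref{thm:FG} and Lemma \ref{lem:rank}, the Koszul complex and its dual are resolutions
\begin{equation}\label{eq:koszul}
\VV_\lambda\otimes\textstyle\bigwedge^\bullet T_\lambda\longrightarrow\LL_\lambda,\qquad
\LL_\lambda\longrightarrow\VV_\lambda^\vee\otimes\bigwedge^\bullet T_\lambda .
\end{equation}
Both are finite in each weight.

As a $\fg[t]$-module, $(\VV_\lambda^\vee)^\theta$ is coinduced from the $\fg$-module $R_\lambda^*$. Lemma \ref{lem:shapiro} thus gives $H(\VV_\lambda\otimes\VV_\lambda^\vee)=\CC$, in weight and ghost number zero. Resolve the first factor of $\LL_\lambda\otimes\LL_\lambda$ by the first resolution and the second factor by the second. We obtain a spectral sequence converging to $K_\lambda$, whose first page is $\bigwedge T_\lambda\otimes\bigwedge T_\lambda$. Hence $\dim K_\lambda\le\dim K'_\lambda$ in every weight, and $K_\lambda=K'_\lambda$.
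\end{proof}

\subsection{The cohomology in genus $g$}

Let $M$ be a balanced module with $2g+n$ punctures, and glue $a^+$ to $a^-$ for $1\le a\le g$. The $a$-th pair gives fermion modes $\eta^a_{i,m},\xi^a_{i,m}$ and an operator $\sE_a$ on $H(M)$. Operators belonging to different pairs supercommute, because they involve different currents and different ghosts. A class is now called singular if it is singular for every $a$.

For a simple module, the K\"unneth formula gives
\begin{equation}\label{eq:layer}
H\bigl(\LL_\lambda^{\otimes(2g+n)}[d]\bigr)=K_\lambda^{\otimes g}\otimes\LL_\lambda^{\otimes n}[d].
\end{equation}
By Theorem \ref{thm:handle}, its singular classes form the subspace $v_\lambda^{\otimes g}\otimes\LL_\lambda^{\otimes n}[d]$. They have ghost number zero, and they generate \eqref{eq:layer} under the fermion modes with $m<0$.

\begin{prop}\label{prop:layers}
Let $0=M_0\subset\dots\subset M_N=M$ be a composition series up to weight $D$. In weights $\le D$, the sequences
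\[
0\to H(M_{j-1})\to H(M_j)\to H(M_j/M_{j-1})\to0
\]
are exact, and every singular class in $H(M_j)$ has ghost number zero.
\end{prop}

\begin{proof}
We use induction on $j$ and work in weights $\le D$. If $M_j/M_{j-1}$ vanishes in these weights, so does its complex, and there is nothing to prove. Otherwise its cohomology has the form \eqref{eq:layer}.

The connecting homomorphism sends a singular class of \eqref{eq:layer} to a singular class of ghost number one in $H(M_{j-1})$. That class is zero by induction. Since the singular classes generate \eqref{eq:layer}, the connecting homomorphism vanishes, and the sequence is exact.

A singular class of nonzero ghost number in $H(M_j)$ maps to zero in \eqref{eq:layer}. It is therefore a singular class of $H(M_{j-1})$, and so it is zero.
\end{proof}

Thus, up to any given weight, $H(M)$ has a filtration whose factors have the form \eqref{eq:layer}. We call these factors its \emph{layers}.

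\begin{corol}\label{cor:rigid}
Let $M$ be balanced, and put $\sE=\sE_1+\dots+\sE_g$.
\begin{enumerate}
\item An even weight-preserving operator on $H(M)$ of nonzero ghost number that commutes with all fermion modes is zero.
\item $H(M)$ is spanned by its classes of ghost number zero and the images of the fermion modes with $m<0$.
\item There is a unique weight-preserving operator $\sF$ on $H(M)$ such that $(\sE,\sH,\sF)$ is an $\fsl_2$-triple.
\end{enumerate}
\end{corol}

\begin{proof}
Fix $D$ and work in weights $\le D$.

(1) Suppose that the operator vanishes on $H(M_{j-1})$. It then induces a map from the $j$-th layer to $H(M)$. This map sends the singular generators of the layer to singular classes of nonzero ghost number, hence to zero. So the operator vanishes on $H(M_j)$, and we conclude by induction.

(2) This holds for every layer, and it is preserved under extensions.

(3) By Theorem \ref{thm:handle}, on every layer $\sE^k$ maps ghost number $-k$ bijectively onto ghost number $k$, for all $k\ge0$. By the five lemma the same holds on each weight space of $H(M)$. On a finite-dimensional space this property is equivalent to the existence of $\sF$, and $\sF$ is then unique.
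\end{proof}

We will use the following standard fact several times.
\begin{equation}\label{eq:fact}
\parbox{0.8\textwidth}{A linear map between finite-dimensional $\fsl_2$-modules that commutes with $\sE$ and $\sH$ also commutes with $\sF$.}
\end{equation}
Indeed, such a map is a highest weight vector of weight zero in a finite-dimensional module.

\subsection{The action of $Sp(2g)$ and the branching rules}

We now take $M=\bV_{2g+n}$. The images of $\eta_i$ and $\xi_i$ at the $a$-th pair of punctures define classes $\eta^a_i,\xi^a_i\in\bV_{g,n}$, whose modes are the fermion modes. Each $\sE_a$ is a derivation of $\bV_{g,n}$, with
\[
\sE_a\eta^{a'}_i=\delta_{aa'}\,\xi^a_i,\qquad\sE_a\xi^{a'}_i=0.
\]

\begin{theo}\label{thm:sp}
The group $Sp(2g,\CC)$ acts faithfully on $\bV_{g,n}$ by weight-preserving vertex algebra automorphisms, with the following properties.
\begin{enumerate}
\item The action fixes the currents at the $n$ punctures. Its Lie algebra contains $\sE_1,\dots,\sE_g$, and it contains the ghost number $\sH$ as the matrix $\operatorname{diag}(1_g,-1_g)$.
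\item For each $i$, the classes $\xi^1_i,\dots,\xi^g_i,\eta^1_i,\dots,\eta^g_i$ transform as the standard basis of $\CC^{2g}$.
\item These classes and the $Sp(2g,\CC)$-invariants generate $\bV_{g,n}$ as a vertex algebra.
\end{enumerate}
\end{theo}

The derivations $\sE_a$ do not mix the handles. We obtain one that does by cutting the surface along one more circle.

\begin{lemma}\label{lem:extra}
There is a weight-preserving derivation $\sE_0$ of $\bV_{g,n}$, of ghost number two, that annihilates the currents at the $n$ punctures and satisfies
\[
\sE_0\eta^a_i=\xi^1_i+\dots+\xi^g_i,\qquad\sE_0\xi^a_i=0\qquad(1\le a\le g,\ 1\le i\le r).
\]
\end{lemma}

\begin{proof}
For $g=1$ take $\sE_0=\sE_1$. Let $g\ge2$. Give $X=\bV_{g+1}$ the punctures $1^+,\dots,g^+,0^+$. Give $Y=\bV_{g+n+1}$ the punctures $0^-,1^-,\dots,g^-$, followed by $n$ others. Let $C_0$ be the complex obtained from $X\otimes Y$ by gluing $0^+$ to $0^-$. By Theorem \ref{thm:A}(2) its cohomology is $\bV_{2g+n}$, in ghost number zero.

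Let $C_0'\subset C_0$ be spanned by the elements of negative ghost number and the cocycles of ghost number zero. It is a differential graded vertex subalgebra and contains the currents at all unglued punctures. The maps
\[
C_0\longleftarrow C_0'\longrightarrow\bV_{2g+n}
\]
are quasi-isomorphisms of differential graded vertex algebras. Now glue $a^+$ to $a^-$ for $1\le a\le g$ in all three. Each weight space becomes a finite-dimensional double complex, so the maps remain quasi-isomorphisms. Hence $\bV_{g,n}$ is the cohomology of the complex $\widehat C$ in which all $g+1$ pairs of punctures of $X\otimes Y$ are glued.

Each pair $e\in\{0,\dots,g\}$ gives a homomorphism $U\to\widehat C$, and the images for different pairs commute. We obtain elements $\hat\eta^e_i,\hat\xi^e_i\in\widehat C$ with
\[
Q\hat\eta^e_i=S_i\otimes1-1\otimes S_i,\qquad Q\hat\xi^e_i=0.
\]
The right side of the first equation does not depend on $e$, since $X$ and $Y$ are balanced. So for $a\ge1$ the elements $\hat\eta^a_i-\hat\eta^0_i$ and $\hat\xi^a_i$ are cocycles. They lie in the complex built from $C_0'$, and the second quasi-isomorphism annihilates $\hat\eta^0_i$. They therefore represent $\eta^a_i$ and $\xi^a_i$. Let $\xi^0_i\in\bV_{g,n}$ be the class of $\hat\xi^0_i$.

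Let $\sE_0$ be the derivation induced by the operator $\sE$ of the pair $0$. It annihilates the currents and the $\xi^a_i$, and $\sE_0\eta^a_i=-\xi^0_i$ by Proposition \ref{prop:fermions}. The same proposition gives, for $k\ge0$, $1\le a\le g$ and $0\le e\le g$,
\[
(\eta^a_j)_{(k)}\xi^e_i=(\delta_{ae}-\delta_{0e})\,(S_j)_{\{k\}}S_i,\qquad(\xi^a_j)_{(k)}\xi^e_i=0.
\]
Hence $\xi^0_i+\xi^1_i+\dots+\xi^g_i$ is singular. It has ghost number one, so it vanishes by Proposition \ref{prop:layers}. This gives the formula for $\sE_0\eta^a_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sp}]
Let $\sF$ be the operator of Corollary \ref{cor:rigid}(3). Each product $(k)$ restricts to a linear map from a tensor product of two weight spaces to a weight space. This map commutes with the derivations $\sE$ and $\sH$. By \eqref{eq:fact} it commutes with $\sF$, so $\sF$ is a derivation. By \eqref{eq:fact} again, $\sF$ annihilates the currents at the punctures, and
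\[
\sF\xi^a_i=\eta^a_i,\qquad\sF\eta^a_i=0.
\]

We may take $\tilde S_1$ to be $\epsilon$ times the Sugawara vector. Then $(S_1)_{\{3\}}S_1=-\frac12h^\vee\dim\fg$, and $(\eta^a_1)_{(3)}\xi^{a'}_1$ is $\delta_{aa'}$ times this nonzero scalar. So the $2g$ classes $\xi^a_1,\eta^a_1$ are linearly independent.

Let $\mathfrak s$ be the Lie algebra of derivations generated by $\sE_0,\sE_1,\dots,\sE_g$ and $\sF$. It is graded by ghost number. Each generator acts on the classes $\xi^a_i,\eta^a_i$ by a matrix that does not depend on $i$. This defines a homomorphism $\pi:\mathfrak s\to\fsp_{2g}$. For a symmetric $g\times g$ matrix $B$ write
\[
e(B)=\begin{pmatrix}0&B\\0&0\end{pmatrix},\qquad f(B)=\begin{pmatrix}0&0\\B&0\end{pmatrix}.
\]
Then $\pi(\sF)=f(1)$, and $\pi(\sE_a)=e(E_{aa})$ for $a\ge1$, where $E_{aa}$ is a diagonal matrix unit. Also $\pi(\sE_0)=e(O)$, where all entries of $O$ are $1$. We have
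\[
\bigl[[e(B),f(1)],e(B')\bigr]=e(BB'+B'B),\qquad\bigl[f(1),[e(B),f(1)]\bigr]=2f(B).
\]
Taking the anticommutator of $O$ with $E_{aa}$ and then with $E_{a'a'}$, for $a\ne a'$, gives $E_{aa'}+E_{a'a}$. Hence the image of $\pi$ contains all $e(B)$ and all $f(B)$. These generate $\fsp_{2g}$, so $\pi$ is surjective.

The kernel of $\pi$ is a graded ideal. Its elements annihilate all $\xi^a_i$ and $\eta^a_i$, so they commute with the fermion modes. By Corollary \ref{cor:rigid}(1) the kernel lies in ghost number zero. The generators of $\mathfrak s$ have ghost number $\pm2$, so they commute with the kernel. Thus $\mathfrak s$ is a central extension of $\fsp_{2g}$, and it splits by Whitehead's lemma.

Now $\sH=[\sE,\sF]$ lies in $\mathfrak s$, and each generator is a multiple of its bracket with $\sH$. So $\mathfrak s$ is perfect, and $\pi$ is an isomorphism. The weight spaces are finite-dimensional and $Sp(2g,\CC)$ is simply connected. The action of $\mathfrak s$ therefore integrates to an action by automorphisms. It is faithful on the span of the $\xi^a_1,\eta^a_1$. This proves (1) and (2).

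For (3), let $N$ be the span of the images of the fermion modes with $m<0$. It is stable under $Sp(2g,\CC)$. By Corollary \ref{cor:rigid}(2), $\sH$ acts by zero on $\bV_{g,n}/N$. Since $\fsp_{2g}$ is simple, it acts trivially on this quotient. By complete reducibility, $\bV_{g,n}$ is the sum of $N$ and the invariants. Induction on the weight finishes the proof.
\end{proof}

The elements $\sH_a=[\sE_a,\sF]$, for $1\le a\le g$, span a Cartan subalgebra of $\fsp_{2g}$, and their sum is $\sH$. We define $\sch\bV_{g,n}$ as the trace of $(-1)^{\sH}q^{\mathrm{wt}}\prod_ay_a^{\sH_a}\prod_pz_p$.

\begin{theo}\label{thm:branch}
The supercharacter of $\bV_{g,n}$ is given by \eqref{eq:main}. As a graded module for $Sp(2g,\CC)\times\widehat\fg^{\oplus n}$, it has the same composition factors as \eqref{eq:branch}.
\end{theo}

\begin{proof}
The characters of the simple graded modules are linearly independent, as one sees from their lowest weight spaces. We combine Theorem \ref{thm:A}(3) with $\ch\LL_\lambda=\Phi_\lambda(1)\ch\VV_\lambda$. It follows that the multiplicity of $\LL_\lambda^{\otimes(2g+n)}[d]$ in $\bV_{2g+n}$ is the coefficient of $q^d$ in
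\[
q^{(2g-2+n)\langle\lambda,\rho^\vee\rangle}\,\Phi_\lambda(1)^{-2}.
\]
By Proposition \ref{prop:layers}, each such factor contributes one layer \eqref{eq:layer} to $\bV_{g,n}$.

The maps in that proposition commute with $\sH$ and all $\sE_a$. By \eqref{eq:fact} they commute with $\sF$, and hence with all $\sH_a$. On a layer, the uniqueness of $\sF$ shows that it is the sum of the lowering operators of the $g$ factors $K_\lambda$. So $\sH_a$ acts there as the ghost number of the $a$-th factor. By Theorem \ref{thm:handle}, this factor has supercharacter $\Phi_\lambda(y_a)\Phi_\lambda(y_a^{-1})$. Summing over the layers gives \eqref{eq:main}.

The right side of \eqref{eq:main} is also the supercharacter of \eqref{eq:branch}. Parity is determined by the action of $-1\in Sp(2g,\CC)$, so the ordinary characters agree as well. They determine the composition factors.
\end{proof}

\subsection{Quantum Hamiltonian reductions at the punctures}

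For a nilpotent element $f\in\fg$, let $H_f$ denote quantum Hamiltonian reduction for the Dynkin grading. On graded $\fg[t]$-integrable modules it is concentrated in degree zero, and so it is exact. The weight spaces of $H_f(\VV_\lambda)$ are finite-dimensional, and its weights are bounded below. The reduction $H_f(\VV_0)$ is the $W$-algebra of $f$. For these facts see \cite{KW,A2}.

Let $n\ge1$. The theory with regular punctures of types $f_1,\dots,f_n$ has the vertex algebra
\[
\bV_{g,\mathbf f}=H_{f_1}\cdots H_{f_n}(\bV_{g,n}),
\]
where $H_{f_p}$ is applied at the $p$-th puncture \cite{BPRR}.

\begin{theo}\label{thm:red}
The group $Sp(2g,\CC)$ acts faithfully on $\bV_{g,\mathbf f}$ by automorphisms. The algebra is a direct sum of $Sp(2g,\CC)$-stable subspaces indexed by $\lambda\in P^+$. The supercharacter of the $\lambda$-th subspace is the $\lambda$-th term of \eqref{eq:main}, with each $\ch\LL_\lambda(q,z_p)$ replaced by $\Phi_\lambda(1)\ch H_{f_p}(\VV_\lambda)$.
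\end{theo}

\begin{proof}
The group fixes the currents, so it acts on the reduction by automorphisms. Let $\bV^\lambda\subset\bV_{g,n}$ be the generalized eigenspace on which the $S_{i,0}$ have the eigenvalues $\chi_\lambda(S_i)$. Then $\bV_{g,n}=\bigoplus_\lambda\bV^\lambda$. Each summand is stable under the group and the currents, and its supercharacter is the $\lambda$-th term of \eqref{eq:main}.

Consider a graded subquotient of $\bV^\lambda$ that vanishes in weights $\le D$. It is a union of finite extensions of quotients of $\VV_\lambda^{\otimes n}[d]$ with $d>D$. By exactness, its reduction vanishes in weights $\le D-D_0$, where $D_0$ depends only on $\lambda$ and $\mathbf f$. We can therefore compute the character of the reduction of $\bV^\lambda$ one composition factor at a time. Exactness applied to the first resolution in \eqref{eq:koszul} gives
\[
\ch H_f(\LL_\lambda)=\Phi_\lambda(1)\ch H_f(\VV_\lambda),
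\]
and the formula follows.

Finally, $t_1(0)=0$ and $t_2(0)=1$. So the summand with $\lambda=0$ contains the standard representation of $Sp(2g,\CC)$ in weight two, and the action is faithful.
\end{proof}

\end{document}
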